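\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
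\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The disc embedding theorem and amenable groups]{The $4$-dimensional disc embedding theorem and amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group is good, meaning that it has the $\pi_1$-null disc property, if and only if it is amenable. In particular the disc embedding theorem, with geometrically dual spheres, holds in every $4$-manifold with amenable fundamental group, as do topological surgery and the $s$-cobordism theorem.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{disc embedding theorem} is the source of surgery theory and of the $s$-cobordism theorem for topological $4$-manifolds \cite{F82,F84,FQ}. In the form established by Powell, Ray, and Teichner \cite[Theorem~A]{PRT}, it turns discs with algebraically dual spheres into disjointly embedded discs with geometrically dual spheres. It requires the fundamental group of the ambient manifold to be \emph{good}. This is a geometric condition, recalled in Definition~\ref{def:good}, which asks that every capped grope contain a disc whose double point loops die in the group.

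Freedman showed that elementary amenable groups are good \cite{F84}. Freedman--Teichner \cite{FT} and Krushkal--Quinn \cite{KQ} added the groups of subexponential growth, and hence the class $\mathcal{SG}$ that these generate under subgroups, quotients, extensions, and direct limits. Recently Krushkal \cite{Kru26} proved that groups of finite \emph{collision rank} are good, and found good groups outside $\mathcal{SG}$ among the topological full groups of Sturmian subshifts. In the other direction, two preprints of OpenAI \cite{OAa,OAb} give counterexamples to disc embedding for unrestricted fundamental groups, with the consequence that a group containing a nonabelian free group is not good.

These results leave undecided both the general amenable group and the nonamenable groups without free subgroups. In this article we settle both cases.

\subsection{The disc embedding theorem}

Write $\lambda$ for the equivariant intersection form and $\wt\mu$ for the reduced self-intersection number, as in \cite{PRT}. Spheres $\{\ol g_i\}$ are \emph{geometrically dual} to discs $\{\ol f_i\}$ if $\ol f_i\cap\ol g_j$ is one transverse point for $i=j$ and is empty otherwise.

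\begin{theoremalpha}[Disc embedding theorem for amenable groups]\label{thm:A}
Let $M$ be a connected topological $4$-manifold with amenable fundamental group. Let $f_1,\dots,f_k\colon (D^2,S^1)\to(M,\partial M)$ be continuous maps whose restrictions to the boundary form a locally flat embedding. Suppose that $g_1,\dots,g_k\in\pi_2(M)$ satisfy
\[
\lambda(f_i,g_j)=\delta_{ij},\qquad \lambda(g_i,g_j)=0,\qquad \wt\mu(g_i)=0\qquad\text{for all }i,j.
\]
Then the circles $f_i|_{S^1}$ bound pairwise disjoint, locally flat embedded discs $\ol f_i$, and the classes $g_i$ are represented by framed, generically immersed spheres $\ol g_i$ geometrically dual to these discs. If $f_i$ is a generic immersion, then $\ol f_i$ can be chosen to induce the same framing on the boundary.
\end{theoremalpha}

With `good' in place of `amenable', this is \cite[Theorem~A]{PRT}. So Theorem~\ref{thm:A} is a consequence of the following characterisation, which is our main result.

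\begin{theoremalpha}\label{thm:B}
A group is good if and only if it is amenable.
\end{theoremalpha}

\begin{remark}
Theorem~\ref{thm:B} shows that Theorem~\ref{thm:A} cannot be improved by finding more good groups. We do not prove that every nonamenable group is the fundamental group of a $4$-manifold in which the conclusion of Theorem~\ref{thm:A} fails. In such a manifold the discs could run over $2$-handles that impose the relations of the group, and our obstruction does not address this.
\end{remark}

\subsection{Outline of the proof}

Both implications concern the problem of sharing out the edges of a graph among their endpoints.

Suppose that $\Gamma$ is amenable. We use grope splitting \cite{Kru00}, and the uniform intersection patterns of Krushkal and Quinn \cite{KQ}, to arrange that each branch of a capped grope has three caps and is surrounded, to a large distance, by a well defined trivalent tree of double points labelled by $\Gamma$. If every branch could choose one cap so that no two chosen caps meet, then surgery along these caps would give an embedded disc. Choosing by a local rule is the \emph{sinkless orientation} problem of distributed computing, which has no solution on general trees \cite{BFH}. We solve it, using a F{\o}lner set, wherever the tree maps injectively to $\Gamma$; compare the orientations of amenable forests in \cite{NV}. Elsewhere there are short paths with trivial product. Krushkal and Quinn use such paths to eliminate branches. We select them by a second local rule, which is compatible with the first.

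Now suppose that $\Gamma$ is nonamenable and good. We plumb copies of a standard $4$-manifold along a finite graph with many edges and large girth. After labelling the graph at random by elements of $\Gamma$, in the manner of \cite{Gro}, goodness provides discs that allow us to cut the plumbing along a $3$-manifold for each edge, so that many commutator relations hold in each piece. We then use deformations of $\SL_2$ representations to assign each edge to an endpoint, with at most ten edges assigned to any vertex. The graph has too many edges for this.

\begin{remark}\label{rem:credit}
The strategy of the obstruction comes from \cite{OAa,OAb}. From there we take the plumbing with independently conjugated commutators, the cuts with torus boundary, the $\SL_2$ deformation spaces and their Mayer--Vietoris transversality, the first order boundary parameters, and the Koszul complexes truncated by Frobenius, together with the use of exterior differentiation on them. Those papers treat graphs with one or two vertices. They construct Chern--Simons potentials in characteristic zero, which are then made algebraic and specialised. We need graphs of large girth, since $\Gamma$ may have no free subgroup, and we obtain an alternative for each edge separately. We also work in characteristic three from the start, since it turns out that no potential is needed: an almost closed $1$-form in the sense of \cite{Beh}, supplied by Poincar\'e duality, is enough. No result of \cite{OAa,OAb} is assumed, so we obtain in particular a short proof that nonabelian free groups are not good.
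\end{remark}

\subsection*{Conventions}
Groups are discrete. We use two standard descriptions of amenability. By F{\o}lner's criterion, if $\Gamma$ is amenable, $S\subseteq\Gamma$ is finite, and $\varepsilon>0$, then there is a finite set $\Phi\subseteq\Gamma$ with $|\Phi\cap\Phi s|>(1-\varepsilon)|\Phi|$ for all $s\in S$. By Kesten's criterion \cite{Kes}, if $\Gamma$ is nonamenable, then the average of some finite family of elements of $\Gamma$ has norm less than one on $\ell^2(\Gamma)$. We write $[x,y]=xyx^{-1}y^{-1}$ in a group. From Section~\ref{sec:defs} onwards, manifolds are smooth and corners are rounded.

\subsection*{Outline}
Section~\ref{sec:apps} lists applications, and Section~\ref{sec:defs} recalls the operations on capped gropes. In Section~\ref{sec:amenable} we prove that amenable groups are good. The obstruction is set up in Section~\ref{sec:plumbing} and proved in Section~\ref{sec:koszul}. Section~\ref{sec:proofs} completes the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

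\section{Applications}\label{sec:apps}

The results cited in the next statement are proved for good groups, so Theorem~\ref{thm:B} applies to them directly.

\begin{corollary}
The following hold whenever the fundamental group is amenable.
\begin{enumerate}
\item The sphere embedding theorem \cite[Theorem~B]{PRT} and the surface embedding theorem \cite{KPRT}, with geometrically dual spheres.
\item The topological $5$-dimensional $s$-cobordism theorem \cite[Theorem~7.1A]{FQ}.
\item The exactness of the topological surgery sequence in dimension four \cite[Theorem~11.3A]{FQ}.
\end{enumerate}
\end{corollary}

For example, the topological full group of every Cantor minimal system is amenable \cite{JM}, and hence good. So is the Basilica group, which lies outside $\mathcal{SG}$ and embeds in a finitely presented amenable group \cite{GZ,BV}. Thus there are closed $4$-manifolds with good fundamental group outside $\mathcal{SG}$. The examples in \cite{Kru26} are not finitely presented, and the question of finding finitely presented ones is raised there.

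On the other hand, noncyclic free Burnside groups of large odd exponent \cite{Adi} and the finitely presented group of Lodha and Moore \cite{LM} are nonamenable. So they are not good, although they have no nonabelian free subgroups. Combining Theorem~\ref{thm:B} with \cite[Theorem~1.1]{Kru26} also shows that groups of finite collision rank are amenable.

\section{Definitions and operations}\label{sec:defs}

We use the language of capped gropes from \cite[Chapter~2]{FQ} and \cite{DET}. A \emph{model} disc-like capped grope is the standard untwisted $4$-dimensional thickening of the corresponding $2$-complex. It is a $4$-ball, in which the caps are $2$-handles. A \emph{capped grope} is obtained from finitely many models by plumbing caps to each other and to themselves, and we call the plumbings \emph{double points}. It is \emph{disc-like} if there is only one model. In height $1.5$, each dual pair of curves on the base surface carries one cap and one capped surface.

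\begin{definition}[\cite{FT}, {\cite[Definition~3.2]{PRT}}]\label{def:good}
A group $\Gamma$ is \emph{good} if the following holds for each disc-like capped grope $G^c$ of height $1.5$ and each homomorphism $\phi\colon\pi_1(G^c)\to\Gamma$. The attaching region of $G^c$ is the framed boundary of an immersed disc in $G^c$ whose double point loops lie in $\ker\phi$.
\end{definition}

Given $G^c$ and $\phi$, form the associated principal $\Gamma$-bundle, with $\Gamma$ acting on the left, and fix a lift of the model to it. Any surface constructed in the model, or obtained from such a surface by a homotopy, then has a preferred lift. A \emph{directed double point} is a double point with an ordering $(P,P')$ of its sheets; it starts on $P$ and ends on $P'$. Its \emph{label} is the element $g\in\Gamma$ such that, above this point, the preferred lift of $P$ meets the $g$-translate of the preferred lift of $P'$. Reversing the direction inverts the label. We seek a disc all of whose labels are trivial.

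The following operations preserve the framed attaching region. The first two take place in the model, so every double point of the result is a parallel copy of an old one, with the same label.

\smallskip\noindent\emph{Surgery} \cite[Section~1.2]{KQ}. Given dual subgropes, discard one, and surger the surface below using two parallel copies of the other.

\smallskip\noindent\emph{Splitting} \cite{Kru00}, \cite[Section~2.3]{KQ}. Take a cap or an upper surface stage, and an arc that cuts it in two and avoids double points and higher stages. Tube the surface below along the arc. This replaces the cap or stage by its two pieces, and replaces the dual subgrope by two parallel copies.

\smallskip\noindent\emph{Contraction and push-off} \cite[Section~2.3]{FQ}, \cite[Section~3]{PRT}. A dual pair of caps can be removed by symmetric surgery, using two copies of each. All other sheets meeting these caps can then be pushed off the result, by a regular homotopy supported near the caps and their boundary curves. The only new double points created by the push-off are between sheets that were pushed.

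\begin{lemma}\label{lem:potential}
Let $\Sigma^c$ be a framed disc-like capped surface immersed in $G^c$, with a preferred lift, whose double points may involve the base as well as the caps. Suppose that each dual pair $q$ of caps is given an element $\gamma(q)\in\Gamma$. For a sheet $P$, put $\gamma(P)=\gamma(q)$ if $P$ lies in a cap of $q$, and $\gamma(P)=1$ if $P$ lies in the base. If every directed double point $(P,P')$ has label $\gamma(P)^{-1}\gamma(P')$, then the framed boundary of $\Sigma^c$ bounds an immersed disc in $G^c$ with trivial labels.
\end{lemma}

\begin{proof}
Contract a pair $q$ and push off all sheets of the base and of the other caps. Double points among the two caps of $q$ have trivial label, and they become double points of the base. A pushed sheet $P$ appears near the preferred lift of $q$ as its translate by $\gamma(q)^{-1}\gamma(P)$. So a new double point between pushed sheets $P$ and $P'$ has label
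\[
\big(\gamma(q)^{-1}\gamma(P)\big)^{-1}\gamma(q)^{-1}\gamma(P')=\gamma(P)^{-1}\gamma(P').
\]
The hypothesis is therefore preserved. Repeat until no caps remain.
\end{proof}

\section{Amenable groups are good}\label{sec:amenable}

\subsection{Marking trees}

Let $\FF$ be a free group with a fixed finite basis. Call the basis elements and their inverses \emph{letters}. The Cayley tree of $\FF$ has an edge from $v$ to $va$ for every $v\in\FF$ and every letter $a$.

\begin{proposition}\label{prop:rule}
Let $\phi\colon\FF\to\Gamma$ be a homomorphism to an amenable group. There are an integer $R$ and a rule that, for each trivalent subtree $T$ of the Cayley tree and each vertex $v\in T$, marks one or two edges of $T$ at $v$ and specifies $\gamma(v)\in\Gamma$, with the following properties.
\begin{enumerate}
\item The letters of the edges marked at $v$, and the element $\gamma(v)$, depend only on the ball of radius $R$ about $1$ in $v^{-1}T$.
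\item If only one edge is marked at $v$, then $\gamma(v)=1$.
\item If the edge from $v$ to $va$ is marked at both ends, then $\gamma(va)=\gamma(v)\phi(a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite set $\Phi\subseteq\Gamma$, of cardinality $N$ say, such that
\begin{equation}\label{eq:folner}
|\Phi\cap\Phi\,\phi(a)^{-1}|>2N/3\qquad\text{for every letter }a.
\end{equation}
A \emph{null word} is a reduced word in $\ker\phi$ of length between $1$ and $N$. Fix total orders on $\Phi$, on the letters, and on the null words. Call a vertex of $T$ \emph{red} if it lies on a path in $T$ that spells a null word, and \emph{blue} otherwise.

Let $v$ be red. Consider the pairs $(w,i)$ such that some path in $T$ spelling the null word $w=a_1\cdots a_\ell$ reaches $v$ after $i$ steps, where $0\leq i\leq\ell$. The pair determines the path. Take the least pair in the lexicographic order, mark the edges of its path at $v$, and set $\gamma(v)=\phi(a_1\cdots a_i)$. Only one edge is marked precisely when $i\in\{0,\ell\}$, and then $\gamma(v)=1$.

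Let $v$ be blue, and let $x\in\Phi$. Consider the subforest spanned by the blue vertices $u$ with $x\phi(v^{-1}u)\in\Phi$, and let $C(v,x)$ be its component containing $v$. The map $u\mapsto x\phi(v^{-1}u)$ is injective on any subtree of $C(v,x)$ with at most $N+1$ vertices, since two vertices with the same image would be joined by a path spelling a null word. Hence $C(v,x)$ has at most $N$ vertices, and the map is injective on all of it. Its \emph{root} is the vertex with least image in $\Phi$. For an edge $e$ at $v$, let $m(v,e)$ be the number of $x\in\Phi$ for which $e$ is the first edge on the path from $v$ to the root of $C(v,x)$. These three numbers sum to at most $N$. Mark an edge minimising $m(v,e)$, breaking ties by the order on letters, and set $\gamma(v)=1$. The marked edge satisfies $m(v,e)\leq N/3$.

Properties (1), with $R=2N$, and (2) hold by construction. For (3), suppose that the edge $e$ from $v$ to $v'=va$ is marked at both ends. A red vertex only marks edges with two red ends, so $v$ and $v'$ have the same colour.

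Suppose that they are blue. Whenever $x$ and $x\phi(a)$ both lie in $\Phi$, the trees $C(v,x)$ and $C(v',x\phi(a))$ coincide, contain $e$, and have the same root. The edge $e$ leads towards this root from exactly one of its ends. So $m(v,e)+m(v',e)>2N/3$ by \eqref{eq:folner}, a contradiction.

Thus both are red. Let $(w,i)$ and $(w',i')$ be their chosen pairs. The path chosen by $v$ has $v'$ in position $i+\epsilon$, and the path chosen by $v'$ has $v$ in position $i'+\epsilon'$, for some $\epsilon,\epsilon'\in\{\pm1\}$. By minimality,
\[
w=w',\qquad i'\leq i+\epsilon,\qquad i\leq i'+\epsilon'.
\]
If either inequality is an equality, then the two paths coincide and (3) follows. Otherwise $\epsilon=\epsilon'=1$ and $i=i'$. Then the $(i+1)$-st letter of $w$ equals both $a$ and $a^{-1}$, which is impossible.
\end{proof}

\subsection{Uniform capped gropes}

Let $G^c$ be a disc-like capped grope of height $1.5$, and let $\phi\colon\pi_1(G^c)\to\Gamma$. After splitting, all second stage surfaces have genus one. A \emph{branch} is a dual pair of subgropes on the base. It has three caps: give index $1$ to the cap on the base, and indices $2$ and $3$ to the caps on the second stage. If some cap has no double points, surger along it, and then along the resulting disc if the cap had index $2$ or $3$. This removes its branch and creates no double points. Repeating this, we either obtain an embedded disc, or arrange that every cap has a double point. Assume the latter.

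Partition the directed double points starting on some cap into two nonempty sets. Split the cap accordingly, and then split the second stage if it has acquired genus two. The branch is replaced by two branches, each having one piece of the given cap and parallel copies of the other two caps. A \emph{refinement} of $G^c$ is the result of a sequence of these moves. Every cap of a refinement still has a double point.

Let $\FF$ be the free group whose letters are the directed double points of $G^c$, with reversal as inversion. The labels define a homomorphism $\FF\to\Gamma$, which we also call $\phi$. Each directed double point of a refinement is a parallel copy of a letter, and this letter determines the indices of both caps involved. A \emph{path} in a refinement is a sequence of directed double points, each of which starts on the branch where the previous one ended, but on a different cap. It spells a reduced word in $\FF$. Its \emph{itinerary} is the sequence of indices of the caps on which its terms start. A refinement is \emph{$n$-uniform} if any two paths of length at most $n$, from the same branch and with the same itinerary, spell the same word. The next lemma is a version of the construction of $n$-types in \cite[Section~2.5]{KQ}.

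\begin{lemma}\label{lem:uniform}
For every $n$ there is an $n$-uniform refinement.
\end{lemma}

\begin{proof}
The case $n=0$ is vacuous. Given an $n$-uniform refinement, define the \emph{type} of a directed double point to be the set of words spelled by paths of length at most $n+1$ that begin with it. By uniformity at the branch where the double point ends, a type contains at most one word with each itinerary.

Now refine further, letting parallel copies inherit types. Whenever more than one type starts on a cap, separate one of these types from the others. If $m_i(b)$ is the number of types starting on the $i$-th cap of the branch $b$, then each move lowers $\sum_b(m_1(b)m_2(b)m_3(b)-1)$ by one. So the process ends, with a single type starting on each cap. A path in the result is a parallel copy of a path in the given refinement. If its length is at most $n+1$, then its word belongs to the type of its first term. Hence the result is $(n+1)$-uniform.
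\end{proof}

\begin{theorem}\label{thm:amenable}
Amenable groups are good.
\end{theorem}

\begin{proof}
Continue with the notation above, with $\Gamma$ amenable. Take $R$ from Proposition~\ref{prop:rule}, and pass to an $(R+1)$-uniform refinement. For a branch $b$, let $T(b)\subseteq\FF$ be the set of words spelled by paths from $b$ of length at most $R+1$. By uniformity, and since every cap has a double point, $T(b)$ is the ball of radius $R+1$ about $1$ in some trivalent subtree of the Cayley tree. The three edges at $1$ correspond to the three caps of $b$. Applying the rule at the vertex $1$, we mark one or two caps of $b$ and obtain $\gamma(b)\in\Gamma$.

Suppose that a double point $p$ with letter $a$ starts on $b$ and ends on $b'$. We claim that multiplication by $a$ carries the ball of radius $R$ about $1$ in $T(b')$ onto the ball of radius $R$ about $a$ in $T(b)$. Take a path from $b'$ of length at most $R$, spelling $u$. If it does not start on the cap where $p$ ends, prefix it with $p$. If it does, then by uniformity we may assume that its first term is the reverse of $p$, and we delete that term. In both cases $au\in T(b)$. The two balls have the same cardinality, so the claim follows. Proposition~\ref{prop:rule} now gives
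\begin{equation}\label{eq:gamma}
\phi(a)=\gamma(b)^{-1}\gamma(b')\qquad\text{if both caps through $p$ are marked.}
\end{equation}

Discard the unmarked caps by surgery, as follows. A branch with one marked cap is surgered into the base, using copies of that cap; here $\gamma(b)=1$. If the marked caps have indices $1$ and $j$, surger the second stage along cap $j$, leaving one dual pair of caps on the base. If they have indices $2$ and $3$, surger the base along the capped second stage, leaving two dual pairs. Give each dual pair coming from $b$ the element $\gamma(b)$. By \eqref{eq:gamma}, the resulting capped surface satisfies the hypothesis of Lemma~\ref{lem:potential}, which provides the required disc.
\end{proof}

\section{Plumbings and walls}\label{sec:plumbing}

Let $\kk$ be the field with three elements, $H=\SL_2(\kk)$, and $\fg=\mathfrak{sl}_2(\kk)$. The form $\tr(XY)$ on $\fg$ is nondegenerate, and $[\fg,\fg]=\fg$. The adjoint representation of $H$ is absolutely irreducible, so the operators $\Ad_h$ span $\operatorname{End}_\kk(\fg)$.

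\subsection{Blocks and test curves}

Fix a finite set $J$. The \emph{block} $Q$ is a $4$-ball with one orientable $1$-handle for each $h\in H$. In the $4$-ball choose a trivial system of properly embedded discs $\Delta_p$, called \emph{ports}, indexed by $p\in J\times\{+,-\}$. Their boundaries form an unlink $U$. The group $\pi_1(\partial Q\sm U)$ is free on meridians $\mu_p$ and loops $\ell_h$ running over the handles. Let $\rho$ be the homomorphism from it to $H$ given by $\mu_p\mapsto1$ and $\ell_h\mapsto h$.

Let $G_0$ be the model capped grope of height $2.5$ whose surfaces all have genus one. It has six caps. Without them it is a $1$-handlebody, whose $1$-handles are cancelled by the caps, so the cocores of the caps form a trivial system of discs in the $4$-ball $G_0$; see \cite[Chapter~13]{DET}. In their complement the attaching circle represents
\[
W(x_1,\dots,x_6)=\big[[x_1,x_2],[[x_3,x_4],[x_5,x_6]]\big],
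\]
where $x_i$ is a conjugate of a meridian of the $i$-th cocore, or of its inverse. Identify $G_0$ with $D^3\times[0,1]$, so that the cocores are the products of six trivial arcs with $[0,1]$. The part of the boundary outside $D^3\times\{0\}$ shrinks to a neighbourhood of a star with a leg ending on each cocore boundary. By general position we may therefore assume that the attaching region lies in $D^3\times\{0\}$.

For each choice of six distinct ports $p_1,\dots,p_6$ and of elements $h_1,\dots,h_6\in H$, embed a star with six legs in $\partial Q$, whose $i$-th leg follows $\ell_{h_i}$ and then ends on $\partial\Delta_{p_i}$. Choose the stars to be pairwise disjoint, and to meet $U$ only at their ends. The product of a thin neighbourhood of a star with a short collar of $\partial Q$ is a copy of $G_0$, which meets the ports in the cocores of its caps. Push all but its attaching region into the interior of $Q$. We call these copies the \emph{test gropes}, and their attaching circles the \emph{test curves}. A test curve represents
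\begin{equation}\label{eq:test}
W(x_1,\dots,x_6),\qquad x_i=c_i\,\mu_{p_i}^{\pm1}c_i^{-1},\qquad \rho(c_i)=h_i,
\end{equation}
for some $c_i\in\pi_1(\partial Q\sm U)$.

A \emph{$J$-graph} is an oriented graph with edges labelled by $J$, such that at each vertex the outgoing edges have distinct labels, as do the incoming edges. Given a $J$-graph $\GG$, take a block $Q_v$ for each vertex. For each edge, with tail $v$, head $w$, and label $j$, identify thin tubular neighbourhoods $D^2\times D^2$ of $\Delta_{(j,+)}\subseteq Q_v$ and $\Delta_{(j,-)}\subseteq Q_w$ by exchanging the factors. The result is an oriented $4$-manifold $X_\GG$, the \emph{plumbing}. It is homotopy equivalent to $\GG$ with a circle for each $h\in H$ attached at every vertex. A covering of graphs induces a covering of plumbings. The test gropes of different blocks, or of the same block, now meet only in plumbings of their caps.

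Let $E_v\subseteq\partial Q_v$ be the exterior of the components of $U$ that were used for plumbing. Then $\partial X_\GG$ is the union of the $E_v$, glued along one torus $T_e$ for each edge $e$. On $T_e$, let $\alpha_e$ be the meridian of the port at the tail and let $\beta_e$ be the meridian of the port at the head. Meridians are glued to longitudes, so $\alpha_e$ bounds a disc in the exterior at the head, and $\beta_e$ bounds a disc in the exterior at the tail.

\begin{theorem}\label{thm:obstruction}
Let $\GG$ be a finite connected $J$-graph without loops, and let $S$ be a set of vertices. Suppose that for each $v\in S$, every test curve in $Q_v$ bounds a map of a disc to $X_\GG$ with interior disjoint from $\partial X_\GG$. For a vertex $\wt v$ over $v$ in the universal cover $\wt\GG$, let $\DD_{\wt v}\subseteq X_{\wt\GG}$ be the union of the lifts of these discs with boundary in $Q_{\wt v}$. If the sets $\DD_{\wt v}$ are pairwise disjoint, then at most $10|S|$ edges of $\GG$ have both ends in $S$.
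\end{theorem}

The proof occupies the rest of this section and the next. Assume the hypotheses, and write $X=X_\GG$.

\subsection{Cutting along walls}

\begin{lemma}\label{lem:walls}
There are disjoint, compact, connected, oriented $3$-manifolds $Y_e\subseteq X$ with $\partial Y_e=T_e$, which cut $X$ into connected pieces $V_v\supseteq E_v$, one for each vertex. For $v\in S$, the test curves of $Q_v$ are null-homotopic in $V_v$.
\end{lemma}

\begin{proof}
Map $\partial X$ to $\GG$ by projecting a thin bicollar of $T_e$, disjoint from the test curves, onto $e$, and sending the rest of $E_v$ to $v$. Lift this to $\partial X_{\wt\GG}$, and extend by sending $\DD_{\wt v}$ to $\wt v$. This is a well defined equivariant map from a closed subset of $X_{\wt\GG}$ to the tree $\wt\GG$. The geodesic homotopy joins it equivariantly to the restriction of any equivariant map $X_{\wt\GG}\to\wt\GG$. By Borsuk's homotopy extension theorem in the quotient, we obtain a map $\pi\colon X\to\GG$ that is as prescribed on the boundary and on the discs. Make $\pi$ transverse to the midpoints of the edges, without changing it on those sets. Let $Y_e$ be the component containing $T_e$ of the preimage of the midpoint of $e$. The other components are closed, and so are null-homologous, since $H_3(X)=0$.

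Every component of $X\sm\bigcup Y_e$ meets some $E_v$, since each side of each $Y_e$ does. Suppose that a path in this complement joins $E_v$ to $E_w$, with $v\neq w$. Close it up by a path in $\partial X$. The intersection numbers of the resulting loop with the $Y_e$ are the coefficients of a $1$-chain in $\GG$ with boundary $\pm(v-w)$. They are also its intersection numbers with the full preimages of the midpoints, which are the coefficients of a $1$-cycle. This is a contradiction, so there is one component for each vertex. The discs miss the walls, which proves the last assertion.
\end{proof}

Base $Y_e$ at the point $\alpha_e\cap\beta_e$. Let $B\subseteq\partial X$ be the union of the loops $\ell_h$ in every $E_v$, the standard arcs joining the basepoint of $E_v$ to the basepoints of the adjacent tori, the circles $\alpha_e$, and the standard disc bounded by each $\alpha_e$ at the head of $e$. The inclusion $B\to X$ is a homotopy equivalence, and $B\cap Y_e=\alpha_e$. Put $B_v=B\cap V_v$. Collapsing the arcs in $V_v$, we regard the inclusions as based maps $(Y_e,\alpha_e)\to(V_v,B_v)$. The group $\pi_1(B_v)$ is free on the $\ell_h$ and on the $\alpha_e$ for $e$ outgoing.

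Define $\rho\colon\pi_1(X)\to H$ by sending each $\ell_h$ to $h$ and giving the arcs trivial holonomy. It is trivial on $\pi_1(T_e)$, since $T_e$ lies in a $4$-ball. Cohomology will have coefficients in $\fg$, twisted by $\Ad\rho$. As $H^*(X,B;\fg)=0$, the Mayer--Vietoris sequence shows that the difference of the restrictions from tail and head is an isomorphism
\begin{equation}\label{eq:MV}
\bigoplus_v H^i(V_v,B_v;\fg)\xrightarrow{\ \cong\ }\bigoplus_e H^i(Y_e,\alpha_e;\fg)\qquad\text{for all }i.
\end{equation}

\section{Representations and Koszul complexes}\label{sec:koszul}

In this section, coefficient rings are complete Noetherian local $\kk$-algebras with residue field $\kk$, and $\mm$ denotes the maximal ideal. We compute cohomology using singular simplices with all vertices at the basepoint.

\subsection{Charts}

Let $(V,B)$ be a pair of finite connected complexes, based in $B$, and let $\rho\colon\pi_1(V)\to H$. A \emph{connection} over a ring $O$ is a function $g$ from based loops to $\SL_2(O)$ that reduces to $\rho$. Its \emph{curvature} on a $2$-simplex with edges $x_{01},x_{12},x_{02}$ is $F=g(x_{01})g(x_{12})g(x_{02})^{-1}$. Connections with $F=1$ are called \emph{flat}, and are the homomorphisms lifting $\rho$. If $g$ is flat modulo $I\subseteq\mm$, then modulo $\mm I$ the function $F-1$ is a $2$-cocycle with values in $\fg\otimes I/\mm I$. Multiplying $g$ by $1+x$, for a $1$-cochain $x$ with such values, changes this cocycle by $\delta x$.

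Let $A=\kk[t_1,\dots,t_m]/(t_1^2,\dots,t_m^2)$, and fix a lift $\sigma\colon\pi_1(B)\to\SL_2(A)$ of $\rho|_B$. The next lemma is the usual obstruction calculus, as in \cite{Maz}.

\begin{lemma}\label{lem:chart}
Let $n=\dim H^1(V,B;\fg)$, and let $\ol\varepsilon_1,\dots,\ol\varepsilon_r$ be relative cocycles representing a basis of $H^2(V,B;\fg)$. There are an ideal $I=(s_1,\dots,s_r)\subseteq\mm$ in $O=A[[z_1,\dots,z_n]]$, and a connection $g$ over $O$ equal to $\sigma$ on $B$, such that:
\begin{enumerate}
\item modulo $I$, the connection $g$ is flat, and is universal among lifts of $\rho$ to $A$-algebras that restrict to $\sigma$;
\item modulo $\mm$, the cochains $(\partial g/\partial z_i)g^{-1}$ form a basis of $H^1(V,B;\fg)$;
\item $F\equiv1+\sum_k s_k\ol\varepsilon_k$ modulo $\mm I$.
\end{enumerate}
We call this a \emph{chart}. Suppose that $j\colon(V',B')\to(V,B)$ is a based map with $\rho'=\rho\circ j$, and that $A'\to A$ carries $\sigma'$ to $\sigma\circ j$. Then for any charts there are a local homomorphism $f\colon O'\to O$ extending $A'\to A$, and a matrix $C$ over $O$, with
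\[
f(g')\equiv g\circ j \pmod I,\qquad f(s')=Cs.
\]
Modulo $\mm$, the matrices $\partial f(z')/\partial z$ and $C$ represent $j^*$ on $H^1$ and $H^2$ respectively.
\end{lemma}

\begin{proof}
The lifts in (1) are the solutions of polynomial equations in the entries of finitely many matrices, so there is a universal one. The tangent space of its ring, relative to $A$, consists of the crossed homomorphisms vanishing on $\pi_1(B)$, and so is $H^1(V,B;\fg)$. We may thus write this ring as $O/I$ with $I\subseteq\mm^2+(t_1,\dots,t_m)$. Lift the universal homomorphism to a connection $g$ over $O$, equal to $\sigma$ on $B$. Then (1) and (2) hold. After modifying $g$ by a relative cochain with coefficients in $I$, we have (3) for some $s_k\in I$.

Put $I_1=(s_1,\dots,s_r)+\mm I$. As $g$ is flat modulo $I_1$, universality gives a section of $O/I_1\to O/I$. It is onto on cotangent spaces relative to $A$, and hence is onto. So $I_1=I$, and the $s_k$ generate $I$ by Nakayama's lemma.

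Given $j$, universality provides a map $O'/I'\to O/I$, which we lift to $f$. Its derivative is $j^*$ by (2). The connections $f(g')$ and $g\circ j$ agree on $B'$ and agree modulo $I$, so their curvatures are cohomologous modulo $\mm I$. By (3),
\[
\sum_l f(s'_l)[\ol\varepsilon'_l]=\sum_k s_k\,j^*[\ol\varepsilon_k]\quad\text{in }H^2(V',B';\fg)\otimes I/\mm I.
\]
Since $\mm I=\sum_k\mm s_k$, this gives $C$.
\end{proof}

To a chart we associate the differential graded algebra
\[
\wt K=O/(z_1^3,\dots,z_n^3)\otimes\textstyle\bigwedge(\eta_1,\dots,\eta_r),\qquad d\eta_k=s_k,
\]
and its quotient $K$ by all the $t_i$. Let $\int\colon\wt K\to A$, and likewise $\int\colon K\to\kk$, be the coefficient of $z_1^2\cdots z_n^2\,\eta_1\cdots\eta_r$. We will use three facts.
\begin{itemize}
\item The functional $\int$ vanishes on boundaries, since these have exterior degree less than $r$.
\item An element of $I$ is a boundary, and hence so is its product with any cycle.
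\item The pair $(f,C)$ of Lemma~\ref{lem:chart} induces a map of differential graded algebras $f\colon\wt K'\to\wt K$, with $\eta'\mapsto C\eta$. Indeed cubing is additive in characteristic three, so the cube of any element of $\mm$ lies in $(z_1^3,\dots,z_n^3)$.
\end{itemize}

Fix a nonzero $\xi\in\fg$. For each edge $e$, take a chart for $(Y_e,\alpha_e)$ over $A_e=\kk[t_e]/(t_e^2)$, with $\sigma(\alpha_e)=1+t_e\xi$. For each vertex $v$, take a chart for $(V_v,B_v)$ over the tensor product $A_v$ of the $A_e$ for outgoing $e$, with $\sigma(\ell_h)=h$ and $\sigma(\alpha_e)=1+t_e\xi$ for outgoing $e$. We obtain maps $f\colon\wt K_e\to\wt K_v$ at both ends of $e$, sending $t_e$ to $t_e$ at the tail and to $0$ at the head.

\subsection{The vertices}

\begin{lemma}\label{lem:six}
Let $v\in S$, let $\mu_1,\dots,\mu_6$ be the meridians of the ports of six distinct edges at $v$, and let $\fa_i\subseteq O_v$ be the ideal generated by the entries of $g(\mu_i)-1$. Then $\fa_1\cdots\fa_6\subseteq I_v$.
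\end{lemma}

\begin{proof}
Work in $O_v/I_v$, where $g$ is a homomorphism, and put $\fa=\fa_1\cdots\fa_6$. Let $X_i$ be the trace free part of $g(\mu_i)-1$. Since $\det g(\mu_i)=1$, the trace of $g(\mu_i)-1$ lies in $\fa_i^2$. So the entries of $X_i$ generate $\fa_i$. For $x_i$ as in \eqref{eq:test} we have $g(x_i)-1\equiv\pm\Ad_{h_i}X_i$ modulo $\mm\fa_i$. The test curves are trivial in $\pi_1(V_v)$, so repeated use of the identity
\[
[x,y]-1=\big((x-1)(y-1)-(y-1)(x-1)\big)x^{-1}y^{-1}
\]
gives
\[
W(\Ad_{h_1}X_1,\dots,\Ad_{h_6}X_6)\equiv0\pmod{\mm\fa}\qquad\text{for all }h_1,\dots,h_6\in H,
\]
where $W$ is now read as an iterated Lie bracket. By multilinearity, the $\Ad_{h_i}$ can be replaced by arbitrary endomorphisms of $\fg$. As $[\fg,\fg]=\fg$, the bracket $W$ is not identically zero on $\fg$. Choosing endomorphisms of rank one, we see that every product of one coordinate of each $X_i$ lies in $\mm\fa$. Thus $\fa=\mm\fa$, and $\fa=0$.
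\end{proof}

\subsection{The edges}

Fix an edge and drop it from the notation. Write $y_1,\dots,y_n$ for the variables of its chart, and $\partial_i=\partial/\partial y_i$. Let $I_0\subseteq\kk[[y]]$ be the image of $I$ under $t\mapsto0$. Let $\fb\subseteq\kk[[y]]$ be generated by $I_0$ and by the entries of $g(\beta)-1$ at $t=0$.

\begin{lemma}\label{lem:duality}
The chart has $n$ equations. They may be chosen in the form $\theta_i+tq_i$, with $\theta_i,q_i\in\kk[[y]]$, so that
\[
\partial_j\theta_i\equiv\partial_i\theta_j\quad\text{and}\quad q_i\equiv\sum_m a_m\,\partial_ib_m\pmod{I_0}
\]
for all $i,j$, for some finite collection of elements $a_m\in\kk[[y]]$ and $b_m\in\fb$.
\end{lemma}

\begin{proof}
The groups $H^0$ and $H^3$ of $(Y,\alpha)$ vanish, as does its Euler characteristic. So $r=n$.

Put $R=\kk[[y]]/I_0$, and consider cochains with values in $\fg\otimes R$, twisted by the flat connection $g$. The trace form gives a cup product with values in $R$. The torus $T=\partial Y$ has a fundamental cycle $[\alpha|\beta]-[\beta|\alpha]$ consisting of two triangles, where $[x|x']$ has first edge $x$ and second edge $x'$. Choose a relative fundamental chain $c$ for $Y$ with this boundary. For a $1$-cochain $u$ and a $2$-cochain $x$, define
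\[
\psi(u,x)=\langle u\cup x+x\cup u,\,c\rangle\in R.
\]
By the Leibniz rule, $\psi(u,\delta u')-\psi(u',\delta u)=\langle u'\cup u-u\cup u',\partial c\rangle$ for any $1$-cochains $u,u'$. Since $g(\alpha)=1$ over $R$, it follows that
\begin{equation}\label{eq:stokes}
\psi(u,\delta u')-\psi(u',\delta u)=\tr\Big(u(\beta)\big(u'(\alpha)+\Ad_{g(\beta)}u'(\alpha)\big)\Big)\qquad\text{if }u(\alpha)=0.
\end{equation}

Modulo $\mm$, this shows that $\psi$ induces a pairing $H^1(Y,\alpha;\fg)\times H^2(Y,\alpha;\fg)\to\kk$. We check that it is perfect. Suppose that a relative cocycle $u$ pairs trivially with everything. On cocycles $x$ that vanish on $T$, the pairing is twice the Lefschetz pairing of $H^1(Y;\fg)$ with $H^2(Y,T;\fg)$. Hence $u=\delta\zeta$ for some $\zeta\in\fg$. As $\rho$ is trivial on $T$, we have $\psi(\delta\zeta,x)=2\tr(\zeta\,x(\partial c))$ for every cocycle $x$. The map $H^2(Y,\alpha;\fg)\to H^2(Y;\fg)$ is onto, so $\zeta$ annihilates the image of $H^2(Y;\fg)\to H^2(T;\fg)$. By Lefschetz duality, $\zeta$ comes from $H^0(Y;\fg)$. Thus $u=0$, as required.

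By Lemma~\ref{lem:chart}(3), the trace free part of $F-1$ equals $\sum_k s_k\varepsilon_k$, for some $2$-cochains $\varepsilon_k$ over $O$ that reduce to $\ol\varepsilon_k$. Regard $\partial_1,\dots,\partial_n$ and $\partial_t=\partial/\partial t$ as derivations $O\to R$. For $\nu\in\{1,\dots,n,t\}$ put $u_\nu=(\partial_\nu g)g^{-1}$. Differentiating the curvature gives
\[
\delta u_\nu=\sum_k(\partial_\nu s_k)\,\varepsilon_k.
\]
Also $u_i(\alpha)=0$ for $1\leq i\leq n$, and $u_t(\alpha)=\xi$. The matrix $\psi(u_i,\varepsilon_k)$ over $R$ is invertible, by Lemma~\ref{lem:chart}(2) and the previous paragraph. Lift it to a matrix $L$ over $\kk[[y]]$, and define $\theta_i+tq_i=\sum_kL_{ik}s_k$. These are again the equations of a chart, for another basis of cocycles. In $R$ we have
\[
\partial_j\theta_i=\psi(u_i,\delta u_j),\qquad q_i=\psi(u_i,\delta u_t).
\]
The first expression is symmetric in $i$ and $j$ by \eqref{eq:stokes}. The same formula gives
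\[
q_i=\sum_k\psi(u_t,\varepsilon_k)\,\partial_is_k+\tr\Big(\partial_ig(\beta)\,g(\beta)^{-1}\big(\xi+\Ad_{g(\beta)}\xi\big)\Big).
\]
This has the required form, where the $b_m$ are the $s_k$ and the entries of $g(\beta)-1$, taken at $t=0$.
\end{proof}

We use these equations from now on. Let $\iota_i$ be the odd derivation with $\iota_i\eta_j=\delta_{ij}$. The differential of $K$ is $d=\sum\theta_i\iota_i$, and that of $\wt K=K\otimes A$ is $d+t\iota_q$, where $\iota_q=\sum q_i\iota_i$. Let $\HH$ be the homology of $K$, and let $\NN=\{x\in\HH:\fb x=0\}$.

\begin{lemma}\label{lem:edge}
We have $\iota_q\NN\subseteq\fb\HH$.
\end{lemma}

\begin{proof}
The $\partial_j$ preserve the ideal $(y_1^3,\dots,y_n^3)$, so they act on $K$. For $j<i$ write $\partial_j\theta_i-\partial_i\theta_j=\sum_k\omega_{ijk}\theta_k$, and define
\[
D=\sum_j\iota_j\partial_j-\sum_{j<i}\sum_k\omega_{ijk}\,\eta_k\,\iota_j\iota_i.
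\]
Each of the two sums has anticommutator with $d$ equal to $\sum_{j<i}(\partial_j\theta_i-\partial_i\theta_j)\iota_j\iota_i$. So $D$ anticommutes with $d$, and acts on $\HH$. For $b\in\kk[[y]]$ we have $Db-bD=\sum_j(\partial_jb)\iota_j$. The $\iota_j$ also act on $\HH$, and $I_0$ acts as zero. Hence for $x\in\NN$, Lemma~\ref{lem:duality} gives
\[
\iota_qx=\sum_m a_m\big(D(b_mx)-b_mDx\big)=-\sum_m a_mb_m\,Dx\in\fb\HH.\qedhere
\]
\end{proof}

\subsection{Assigning edges to vertices}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
For each edge $e$, consider the element
\[
Z_e=\prod_i(y_i\otimes1-1\otimes y_i)^2\prod_i(\eta_i\otimes1-1\otimes\eta_i)\in K_e\otimes K_e.
\]
Since $(y_i\otimes1-1\otimes y_i)^3=0$, the first product is annihilated by $b\otimes1-1\otimes b$ for every $b\in\kk[[y]]$. Taking $b=\theta_i$ shows that $Z_e$ is a cycle. Taking $b\in\fb$ shows that the image of $[Z_e]$ in $\HH\otimes(\HH/\fb\HH)$ is annihilated by $\fb\otimes1$. Therefore
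\[
[Z_e]\in\NN\otimes\HH+\HH\otimes\fb\HH.
\]
So $Z_e$ is homologous to a sum of products $c\otimes c'$ of homogeneous cycles, each of which has one of the following forms.
\begin{itemize}
\item \emph{Tail form}: $[c]\in\NN$.
\item \emph{Head form}: $c'$ is the product of a cycle with an entry of $g(\beta_e)-1$.
\end{itemize}

Map $K_e\otimes K_e$ to $\bigotimes_vK_v$ by sending the first factor to the tail of $e$ and the second to the head. We claim that
\begin{equation}\label{eq:nonzero}
\int\prod_eZ_e\neq0,
\end{equation}
where $\int$ is the product of the functionals on the $K_v$. By Lemma~\ref{lem:chart} and \eqref{eq:MV} in degree one, the images of the elements $y_i\otimes1-1\otimes y_i$, for all edges, form a coordinate system on the power series ring in all the vertex variables $z$. Their cubes generate the same ideal as the cubes of the $z$. So the product of their squares generates the socle of the quotient, and is a nonzero scalar multiple of $\prod z^2$. By \eqref{eq:MV} in degree two, the images of the elements $\eta_i\otimes1-1\otimes\eta_i$ are obtained from the exterior generators at the vertices by an invertible matrix. Their product is thus a unit times the product of these generators. This proves \eqref{eq:nonzero}.

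The integral in \eqref{eq:nonzero} depends only on the homology classes of the $Z_e$. Expanding, we can choose one term $c_e\otimes c'_e$ for each edge so that, at every vertex $v$,
\begin{equation}\label{eq:vertex}
\int\prod_{e\text{ outgoing}}f(c_e)\prod_{e\text{ incoming}}f(c'_e)\neq0\qquad\text{in }\kk.
\end{equation}
Assign $e$ to its tail if the chosen term has tail form, and otherwise to its head. Let $v\in S$. It suffices to show that at most five incoming edges, and at most five outgoing edges, are assigned to $v$.

Suppose that six incoming edges are assigned to $v$. Their meridians at $v$ are the $\beta_e$. By Lemma~\ref{lem:six}, the integrand in \eqref{eq:vertex} is an element of $I_v$ times a cycle. It is therefore a boundary, contradicting \eqref{eq:vertex}.

Suppose that six outgoing edges are assigned to $v$, with parameters $t_1,\dots,t_6$. Let $K'$ be the quotient of $\wt K_v$ by the parameters of the other outgoing edges. The factors in \eqref{eq:vertex} from all edges other than these six are defined, and are cycles, in $K'$. Let $e$ be one of the six. By Lemma~\ref{lem:edge},
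\[
\iota_qc_e=dx+\sum_mb_mx_m\quad\text{in }K_e,
\]
where the $x_m$ are cycles and the $b_m$ are the entries of $g(\beta_e)-1$ at $t_e=0$. Since $\beta_e$ is null-homotopic in $V_v$, we have $t_ef(b_m)\in t_eI_v$. So $t_ef(b_m)=t_e\,d\kappa_m$ for some $\kappa_m\in K'$ of degree one. Using $t_e^2=0$, we find that
\[
f(c_e)-t_e\Big(f(x)+\sum_m\kappa_mf(x_m)\Big)
\]
is a cycle in $K'$. Multiplying these six cycles by the other factors gives a cycle $z\in K'$, whose image in $K_v$ is the integrand in \eqref{eq:vertex}, up to sign. The meridian of $e$ at $v$ is $\alpha_e$, and $g(\alpha_e)=1+t_e\xi$. So Lemma~\ref{lem:six} gives $t_1\cdots t_6\in I_v$, and $t_1\cdots t_6\,z$ is a boundary. Hence $t_1\cdots t_6\int z=0$ in $\kk[t_1,\dots,t_6]/(t_1^2,\dots,t_6^2)$. The constant term of $\int z$ therefore vanishes, again contradicting \eqref{eq:vertex}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

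Let $\FF(J)$ be the free group on $J$. An edge path in an oriented graph with edges labelled by $J$ spells a word in $\FF(J)$. The path is \emph{reduced} if it never backtracks.

\begin{lemma}\label{lem:graphs}
Let $\Gamma$ be nonamenable. There are a finite set $J$ and a homomorphism $\phi\colon\FF(J)\to\Gamma$ with the following property. For every $L$ there is a finite connected $J$-graph without loops, having more than ten times as many edges as vertices, in which no reduced path of length between $1$ and $L$ spells an element of $\ker\phi$.
\end{lemma}

\begin{proof}
Take a power of the average in Kesten's criterion. This gives a finite family $(\phi(j))_{j\in J}$ in $\Gamma$, with repetitions allowed, whose average $P$ has norm at most $1/48$ on $\ell^2(\Gamma)$.

Assume that $L\geq2$. Choose a finite $24$-regular graph of girth greater than $L$, for instance the Cayley graph of a suitable finite quotient of the free group of rank $12$. Say it has $n$ vertices, and so $12n$ edges. Orient the edges, and label them independently and uniformly at random from $J$. A reduced path of length $1\leq\ell\leq L$ has distinct edges. The probability that it spells an element of $\ker\phi$ is thus a diagonal matrix coefficient of a product of $\ell$ operators, each equal to $P$ or $P^*$, and is at most $48^{-\ell}$. There are at most $24^\ell n$ reduced paths of length $\ell$. So for some labelling, fewer than $n$ reduced paths of length between $1$ and $L$ spell an element of $\ker\phi$.

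Delete an edge from each of them. More than $11n$ edges remain. Two edges with the same label, both leaving or both entering some vertex, would form such a path of length two. So what remains is a $J$-graph, and one of its components is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Amenable groups are good by Theorem~\ref{thm:amenable}. Suppose, for a contradiction, that $\Gamma$ is good and nonamenable, and take $J$ and $\phi$ from Lemma~\ref{lem:graphs}. Let $X_0$ be the plumbing over the rose with one petal for each element of $J$. It has a single block, and there is a homomorphism $\pi_1(X_0)\to\FF(J)\to\Gamma$.

Contract the top stage tori of all the test gropes in $X_0$ one at a time, each time pushing all remaining caps off the contraction. The contracted tori are then pairwise disjoint. Using them as caps, we obtain pairwise disjoint disc-like capped gropes of height $1.5$, bounded by the test curves. Since $\Gamma$ is good, the test curves bound pairwise disjoint immersed discs whose double point loops have trivial image in $\Gamma$. We may assume that their interiors miss $\partial X_0$.

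The plumbing over the Cayley tree of $\FF(J)$ covers $X_0$. In it, let $\DD$ be the union of the lifts of the discs with boundary in the block at $1$. The set of $u\in\FF(J)$ with $\DD\cap u\DD\neq\emptyset$ is finite, and is contained in $\ker\phi$. Let $L$ bound the lengths of its elements, and let $\GG$ be the graph given by Lemma~\ref{lem:graphs} for this $L$.

Attach trees to $\GG$ to complete it to a covering $\widehat\GG$ of the rose. The universal cover of $\widehat\GG$ is the Cayley tree. Let $u\neq u'$ be vertices of the Cayley tree lying over vertices of $\GG$. The geodesic between them projects to a reduced path with ends in $\GG$, which therefore lies in $\GG$. It spells $u^{-1}u'$, so this element either has length greater than $L$ or lies outside $\ker\phi$. In both cases $u\DD\cap u'\DD=\emptyset$.

The images of these translates of $\DD$ in $X_{\widehat\GG}$ meet only finitely many blocks. Choose a finite connected subgraph $\GG'\subseteq\widehat\GG$ that contains $\GG$ and the vertices of all these blocks. Theorem~\ref{thm:obstruction} applies to $\GG'$, with $S$ the vertex set of $\GG$. It says that $\GG$ has at most ten times as many edges as vertices, contrary to the choice of $\GG$.
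\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group $\pi_1(M)$ is good by Theorem~\ref{thm:amenable}, so \cite[Theorem~A]{PRT} applies.
\end{proof}

\end{document}
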